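\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\nbIS}{\#IS}
\DeclareMathOperator{\nbWIS}{\#WIS}
\newcommand{\numP}{\textsf{\#P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sm}{\setminus}

\title{A dichotomy for counting independent sets\\ in finitely defined graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of counting independent sets exactly in every class of graphs defined by finitely many forbidden induced subgraphs. Call a forest a tripod if each of its components has at most three leaves. If the forbidden graphs include a tripod and the line graph of a tripod, then the independent sets of an $n$-vertex graph in the class can be counted deterministically in time $n^{O(\log^3 n)}$, with arbitrary vertex weights. In all other cases the problem is \numP-hard, even without weights. The algorithm applies more generally to all hereditary classes that exclude a subdivided star and have balanced separators dominated by a bounded number of vertices.
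\end{abstract}

\section{Introduction}

The number of independent sets of a graph is one of the basic quantities of counting complexity. Its weighted version is the partition function of the hard core model, and computing it is \numP-hard~\cite{PB83}. It is therefore natural to ask which structural restrictions make the problem tractable.

This question has mostly been studied one class at a time. Heinrich and M\"uller~\cite{HM21} gave polynomial time algorithms for strongly orderable graphs and for graphs of bounded clique-width, and drew a map of the classes known to be easy or hard. Such a map suggests a broader question: can we tell, from the forbidden induced subgraphs of a class, on which side it lies?

We answer this question for all classes with finitely many forbidden induced subgraphs, with tractability understood as quasi-polynomial time. There are exactly two sources of hardness: long subdivisions of subcubic graphs, and the line graphs of these subdivisions.

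\paragraph{Existing work.}
Counting independent sets remains \numP-hard for planar graphs~\cite{Vad01} and for graphs of maximum degree three~\cite{Gre00}. It is also hard for line graphs, where it amounts to counting matchings~\cite{Val79}. Besides the classes of~\cite{HM21}, it takes polynomial time for chordal graphs~\cite{OUU08}, cocomparability graphs~\cite{DM19} and graphs of bounded treewidth.

For graphs without an induced path $P_t$, Gartland and Lokshtanov~\cite{GL20} found a quasi-polynomial algorithm for the maximum weight independent set problem. Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR21} simplified it and reduced the running time to $n^{O(\log^2 n)}$. Both are branching algorithms, and both can count. With the standard hardness constructions, this settles the classes defined by one forbidden graph: counting is quasi-polynomial if that graph is a disjoint union of paths, and \numP-hard otherwise. It does not settle the case of two forbidden graphs, where the class may contain arbitrarily long induced paths and cycles.

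The closest result to ours is the quasi-polynomial algorithm of Gartland, Lokshtanov, Masa\v{r}\'ik, Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{GLMPPR24} for maximum weight independent set in graphs without a long induced claw. It alternates an elaborate branching procedure with reductions to maximum weight matching. These reductions have no efficient analogue for exact counting, and the dividing line for counting turns out to be different. Like that procedure, our algorithm is driven by balanced separators dominated by few vertices, but it uses a different and much shorter analysis.

Two other classifications for finitely defined classes are related. Lozin and Razgon~\cite{LR22} proved that such a class has bounded treewidth exactly when it excludes a complete graph, a complete bipartite graph, a tripod and the line graph of a tripod. Jerrum~\cite{Jer24} classified the mixing time of the Glauber dynamics for the hard core model on graphs of bounded degree with finitely many connected forbidden graphs.

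\paragraph{Our result.}
Let $\cS$ be the class of \textbf{tripods}, that is, of forests in which every component is a path or a subdivided claw. Let $\cL$ be the class of line graphs of tripods. We write $\nbIS(G)$ for the number of independent sets of $G$, and $\nbWIS(G,w)$ for their total weight, where the weight of a set is the product of the weights of its vertices. Running times omit a factor polynomial in the bit length of the weights.

\begin{theorem}\label{thm:main}
Let $\cF$ be a finite set of graphs.
\begin{enumerate}
\item[(i)] If $\cF$ contains a graph in $\cS$ and a graph in $\cL$, possibly the same one, then $\nbWIS(G,w)$ can be computed for $n$-vertex $\cF$-free graphs $G$ and arbitrary rational weights $w$ in deterministic time $n^{O(\log^3 n)}$ and polynomial space.
\item[(ii)] Otherwise, computing $\nbIS(G)$ is \numP-hard for $\cF$-free graphs $G$, even when the maximum degree is at most three.
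\end{enumerate}
\end{theorem}

No class can satisfy both conclusions unless every problem in \numP\ has a quasi-polynomial algorithm. The triangle, the paw, the bull and the net all belong to $\cL$. So excluding any one of them together with a subdivided claw, however long, puts a class in case~(i). In contrast, excluding the claw, the diamond, $K_4$ and $C_4$ together leaves the problem \numP-hard. In the terms of~\cite{LR22}, the theorem says that the two dense obstructions to bounded treewidth are irrelevant for quasi-polynomial counting, and that the two sparse ones are decisive.

The main content of Theorem~\ref{thm:main} is part~(i); part~(ii) uses standard interpolation. We derive part~(i) from the following statement, which is not restricted to finitely defined classes. The spider $S_{r,t}$ is the subdivided star with $r$ legs of $t$ vertices each. A graph is \textbf{$d$-separable} if every induced subgraph $H$ has a set $Y$ of at most $d$ vertices such that each component of $H\sm N_H[Y]$ has at most $|V(H)|/2$ vertices.

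\begin{theorem}\label{thm:spider}
For fixed $d$, $r$ and $t$, the value $\nbWIS(G,w)$ can be computed in time $n^{O(\log^3 n)}$ and polynomial space if $G$ is a $d$-separable $S_{r,t}$-free graph on $n$ vertices.
\end{theorem}

Chudnovsky, Codsi, Lokshtanov, Milani\v{c} and Sivashankar~\cite{CCLMS25} proved that, for every $t$, there is a $d$ with the following property: every graph that excludes $S_{3,t}$ and the line graphs of all subdivisions of the $t\times t$ wall as induced subgraphs is $d$-separable. Theorem~\ref{thm:spider} thus applies to all these graphs as well. We also obtain a classification for bipartite graphs.

\begin{corollary}\label{cor:bip}
Let $\cF$ be a finite set of graphs. Counting the independent sets of $\cF$-free bipartite graphs takes time $n^{O(\log^3 n)}$ if $\cF$ contains a tripod, and is \numP-hard otherwise.
\end{corollary}

We do not obtain polynomial time in case~(i). That would give a polynomial time algorithm for maximum weight independent set in $P_t$-free graphs for every $t$, which is among the problems recorded as open in~\cite{CR26}.

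\paragraph{Overview.}
Section~\ref{sec:defs} fixes the notation and introduces branching trees. Section~\ref{sec:tech} outlines the algorithm and proves two auxiliary lemmas. Theorem~\ref{thm:spider} and Theorem~\ref{thm:main}(i) are proved in Section~\ref{sec:algo}, and the hardness results in Section~\ref{sec:hard}. Apart from two known \numP-hard problems used as starting points for reductions, the proofs are self-contained.

\section{Problem definition and notations}\label{sec:defs}

\subsection{Graphs and graph classes}

Graphs are finite and simple. A graph is \textbf{$\cF$-free} if none of its induced subgraphs is isomorphic to a member of $\cF$. For $X\subseteq V(G)$, we write $G[X]$ for the subgraph induced by $X$, and $G\sm X$ for $G[V(G)\sm X]$. The set $N[X]$ consists of $X$ and all vertices with a neighbour in $X$, and $N(X)=N[X]\sm X$. Neighbourhoods without a subscript are taken in $G$. Two sets of vertices are \textbf{anticomplete} if they are disjoint and no edge joins them. We identify components with their vertex sets.

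\begin{definition}
The \textbf{spider} $S_{r,t}$ is obtained from $r$ disjoint paths on $t$ vertices by adding a new vertex, its \textbf{centre}, adjacent to one end of each path. We write $S_t$ for $S_{3,t}$ and $L_t$ for the line graph of $S_t$. Thus $L_t$ consists of three disjoint paths on $t$ vertices, with a triangle formed on one end of each.
\end{definition}

Let $kH$ denote the disjoint union of $k$ copies of $H$. Every tripod is an induced subgraph of $kS_t$ for all sufficiently large $k$ and $t$. Its line graph is then an induced subgraph of $kL_t$.

\subsection{Problem definition}

Given a graph $G$, weights $w\colon V(G)\to\mathbb{Q}$ and a set $X\subseteq V(G)$, let
\[
Z(X)=\sum_{\substack{I\subseteq X\\ I\text{ independent}}}\ \prod_{v\in I}w(v)\;.
\]
Our task is to compute $\nbWIS(G,w)=Z(V(G))$. Taking all weights equal to $1$ gives $\nbIS(G)$. We use only two identities:
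\begin{align}
Z(X)&=Z(X\sm\{v\})+w(v)\,Z(X\sm N[v]) &&\text{for every } v\in X, \label{eq:branch}\\
Z(X)&=\prod_{C}Z(C) &&\text{over the components $C$ of $G[X]$.} \label{eq:prod}
\end{align}

\subsection{Branching trees}

A \textbf{branching tree} for $X\subseteq V(G)$ is a rooted binary tree whose nodes are labelled by subsets of $X$, with $X$ at the root. At an inner node with label $X'$ we \textbf{branch} on a vertex $v\in X'$. The two children are labelled $X'\sm\{v\}$ and $X'\sm N[v]$, and the edge to the second child is called an \textbf{inclusion}. The \textbf{cost} of the tree is the largest number of inclusions on a path from the root to a leaf. We usually identify a node with its label.

Replacing each leaf of a branching tree of cost at most $k$ by a branching tree of cost at most $k'$ gives a branching tree of cost at most $k+k'$. By~\eqref{eq:branch}, the values of $Z$ at the leaves determine its value at the root.

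If $G$ has $n$ vertices, then a branching tree of cost $k$ has at most $(n+1)^k$ leaves. Indeed, a path from the root has at most $n$ edges, and a leaf is determined by the positions of the inclusions on its path.

We call a branching tree \textbf{explicit} if, given the path from the root to a node, we can decide in polynomial time whether this node is a leaf and, if not, find the vertex on which it branches. An explicit tree can be traversed in polynomial space, with polynomial time per node.

\section{Outline and technical results}\label{sec:tech}

The aim is to build a branching tree of cost $O(\log^2 n)$ whose leaves induce graphs with components of at most $n/2$ vertices. We can then apply~\eqref{eq:prod} and recurse.

For $P_t$-free graphs, the algorithm of~\cite{PPR21} sorts the induced paths by their ends, and measures progress by the logarithms of the sizes of these groups. If $N[Y]$ is a balanced separator with $Y$ small, then it meets all the paths in a constant fraction of the groups, and some vertex of $Y$ is a good one to branch on. We borrow this way of measuring progress. In our classes there may be exponentially many induced paths, so we record only the first $t$ vertices of each. The difficulty is that $N[Y]$ may now miss almost everything that we record.

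The main observation is that this outcome is useful too. An induced path that reaches $N[Y]$ only after its first $t$ vertices contains, just before it arrives, a possible leg of a spider centred in $Y$. Only a bounded number of such legs can be pairwise anticomplete, so all of them can be destroyed at cost $O(\log n)$. Doing so eliminates every recorded path between separated vertices that $N[Y]$ missed. Thus we make progress whether the separator meets most of the recorded paths or not.

The first lemma is the tool for destroying a family of small sets. The argument is the one used in~\cite{GL20} for disconnected forbidden graphs.

\begin{lemma}\label{lem:packing}
Fix $p,s\ge 1$. Let $G$ be a graph on $n$ vertices, and let $\cA$ be a given family of non-empty sets of at most $s$ vertices, no $p+1$ of which are pairwise anticomplete. Then every $X\subseteq V(G)$ has an explicit branching tree of cost at most $1+ps^2\ln(n+1)$ in which no leaf contains a member of $\cA$.
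\end{lemma}

\begin{proof}
For a node $X'$, let $\cA(X')$ be the family of members of $\cA$ contained in $X'$. If $\cA(X')$ is empty, we make $X'$ a leaf. Otherwise, we choose greedily a maximal subfamily of $\cA(X')$ whose members are pairwise anticomplete. Its union $U$ has at most $ps$ vertices. By maximality, every member of $\cA(X')$ meets $N[U]$. Hence there is a vertex $v\in U$ such that $N[v]$ meets at least $|\cA(X')|/(ps)$ of them. We branch on $v$.

The size of $\cA(X')$ never increases as we descend, and an inclusion multiplies it by at most $1-1/(ps)$. An inner node reached by $j$ inclusions therefore satisfies
\[
1\le |\cA(X')|\le (n+1)^s\,e^{-j/(ps)}\;,
\]
so $j\le ps^2\ln(n+1)$. Reaching a leaf takes at most one more inclusion.
\end{proof}

The second lemma provides the separators. Apart from the value of the constant, it follows from the theorem of~\cite{CCLMS25} quoted in the introduction; see also~\cite{BMNP25}. The case we need has a short direct proof, which starts from the path argument of Gy\'arf\'as~\cite{Gya87}.

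\begin{lemma}\label{lem:separator}
Every $\{S_t,L_t\}$-free graph is $(3t+2)$-separable.
\end{lemma}

\begin{proof}
The hypothesis passes to induced subgraphs, so it is enough to find the set $Y$ for the graph $G$ itself. Let $n=|V(G)|$, and call a set \emph{large} if it has more than $n/2$ vertices. If $G$ has no large component, take $Y=\varnothing$. Otherwise, let $B_0$ be the large component and choose $q_1\in B_0$.

Suppose that we have an induced path $q_1\dots q_i$, that $B_{i-1}$ is the large component of $G\sm N[\{q_1,\dots,q_{i-1}\}]$, and that $B_{i-1}\cup\{q_i\}$ induces a connected graph. If $G\sm N[\{q_1,\dots,q_i\}]$ has no large component, we stop. Otherwise let $B_i$ be that component. Two large sets intersect, so $B_i\subseteq B_{i-1}$. Follow a path from $q_i$ to $B_i$ inside $B_{i-1}\cup\{q_i\}$, and let $q_{i+1}$ be the last vertex before it enters $B_i$. This vertex lies in $N[\{q_1,\dots,q_i\}]$, and it differs from $q_i$, which has no neighbour in $B_i$. So it lies in $B_{i-1}$, and its only neighbour among $q_1,\dots,q_i$ is $q_i$. Since it has a neighbour in $B_i$, the construction can continue.

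Let $Q=q_1\dots q_m$ be the final path. Then $G\sm N[V(Q)]$ has no large component. If $m\le 3t+2$, take $Y=V(Q)$. Otherwise, let
\[
Y=\{q_1,\dots,q_t\}\cup\{q_{m-2t-1},\dots,q_m\}\qquad\text{and}\qquad B=B_{m-1}\;.
\]
The set $B$ is anticomplete to $\{q_1,\dots,q_{m-1}\}$, and $q_m$ has a neighbour in $B$.

We claim that $N(B)\subseteq N[Y]$. Suppose that $x\in N(B)\sm N[Y]$. Then $x$ is not on $Q$, but has a neighbour on $Q$. Let $q_i$ and $q_j$ be its first and last neighbours on $Q$, so that $t+1\le i\le j\le m-2t-2$. Consider the paths
\[
R_1=q_iq_{i-1}\dots q_{i-t}\qquad\text{and}\qquad R_2=q_jq_{j+1}\dots q_{j+t}\;.
\]
Let $R_3$ consist of a shortest path from $x$ to $q_m$ with interior in $B$, followed by $q_{m-1},\dots,q_{m-t}$. The path $R_3$ is induced and has more than $t$ vertices. As $j+t\le m-t-2$, it is disjoint from $R_1$ and $R_2$, and the only edges joining it to these paths are $xq_i$ and $xq_j$. There are three cases.
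\begin{itemize}
\item If $j=i$, then $R_1$, $R_2$ and the first $t$ vertices of $R_3$ induce $S_t$ with centre $q_i$.
\item If $j=i+1$, then the first $t$ vertices of each of the three paths induce $L_t$ with triangle $q_iq_jx$.
\item If $j\ge i+2$, then the first $t$ vertices of $R_1$ and of $R_2$, and the first $t+1$ vertices of $R_3$, induce $S_t$ with centre $x$.
\end{itemize}
Each case is a contradiction, which proves the claim.

It follows that every component of $G\sm N[Y]$ is either disjoint from $B$ or contained in $B$. In the first case it is not large, because $B$ is. In the second case it avoids $N[V(Q)]$, since $q_m\in Y$, and again it is not large.
\end{proof}

\section{The counting algorithm}\label{sec:algo}

We first prove Theorem~\ref{thm:spider}. Increasing the parameters only weakens its hypotheses, so we assume $d\ge1$ and $r,t\ge 2$. Until the end of Lemma~\ref{lem:halve}, $G$ is a fixed $d$-separable $S_{r,t}$-free graph on $n\ge2$ vertices.

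The \textbf{prefix} of a path is the sequence of its first $t$ vertices, or of all its vertices if it has fewer than $t$. For $X\subseteq V(G)$ and an ordered pair $(a,b)$ of vertices of $G$, let $\Pi_X(a,b)$ be the set of prefixes of induced paths from $a$ to $b$ in $G[X]$. We allow $a=b$, and the set is empty if $a$ or $b$ is outside $X$. We measure progress by the \textbf{potential}
\[
\Psi(X)=\sum_{(a,b)\in V(G)^2}\ln\bigl(1+|\Pi_X(a,b)|\bigr)\;.
\]

\begin{lemma}\label{lem:potential}
Let $X'\subseteq X\subseteq V(G)$.
\begin{enumerate}
\item[(a)] The sets $\Pi_X(a,b)$ can be computed in polynomial time.
\item[(b)] We have $\Pi_{X'}(a,b)\subseteq \Pi_X(a,b)$ for all $a,b$, and $0\le\Psi(X')\le\Psi(X)\le tn^2\ln n$.
\item[(c)] If $\Pi_X(a,b)$ is non-empty and at least a fraction $\varphi$ of its members are absent from $\Pi_{X'}(a,b)$, then the term of $(a,b)$ in $\Psi(X)$ exceeds its term in $\Psi(X')$ by at least $\varphi/2$.
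\end{enumerate}
\end{lemma}

\begin{proof}
For (a), list all induced paths $x_1\dots x_j$ of $G[X]$ with $x_1=a$ and $j\le t$. Such a path belongs to $\Pi_X(a,b)$ exactly when either $x_j=b$, or $j=t$ and there is a path from $x_t$ to $b$ in the graph induced by
\[
\{x_t\}\cup\bigl(X\sm N[\{x_1,\dots,x_{t-1}\}]\bigr)\;.
\]
Indeed, a shortest such path extends $x_1\dots x_t$ to an induced path.

For (b), an induced path of $G[X']$ is also an induced path of $G[X]$, and $|\Pi_X(a,b)|\le 1+n+\dots+n^{t-1}\le n^t-1$.

For (c), let $m=|\Pi_X(a,b)|\ge 1$ and $m'=|\Pi_{X'}(a,b)|$. The inequality $\ln z\ge 1-1/z$ gives
\[
\ln\frac{1+m}{1+m'}\ \ge\ \frac{m-m'}{1+m}\ \ge\ \frac{\varphi m}{1+m}\ \ge\ \frac{\varphi}{2}\;.\qedhere
\]
\end{proof}

For a vertex $y$ of $G$, a \textbf{$y$-leg} is a set $\{x_1,\dots,x_t\}$ such that $yx_1\dots x_t$ is an induced path in $G$. Any $r$ pairwise anticomplete $y$-legs would induce $S_{r,t}$ together with $y$, so they do not exist. This packing bound is also used, for a different purpose, in~\cite{CR26}. Note that legs are defined in the fixed graph $G$. The bound therefore remains available after $y$ has been deleted by branching.

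The next lemma is the heart of the algorithm.

\begin{lemma}\label{lem:step}
Suppose that $G[X]$ has a component with more than $n/2$ vertices. Then we can find in polynomial time one of the following:
\begin{enumerate}
\item[(A)] a vertex $y\in X$ with $\Psi(X\sm N[y])\le\Psi(X)-n^2/(32d)$;
\item[(B)] a description of an explicit branching tree for $X$, of cost at most $1+drt^2\ln(n+1)$, in which every leaf $X'$ satisfies $\Psi(X')\le\Psi(X)-n^2/32$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the component with more than $n/2$ vertices. By trying all sets of at most $d$ vertices, we find $Y\subseteq C$ with $|Y|\le d$ such that every component of $G[C\sm N[Y]]$ has at most $|C|/2$ vertices.

Call a pair $(a,b)\in C^2$ \emph{split} if no component of $G[C\sm N[Y]]$ contains both $a$ and $b$. Every $a\in C$ forms a split pair with at least $|C|/2$ vertices $b$. Hence the number $M$ of split pairs satisfies
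\[
M\ge |C|^2/2\ge n^2/8\;.
\]
For a split pair $(a,b)$, the set $\Pi_X(a,b)$ is non-empty because $G[C]$ is connected. Let $\varphi(a,b)$ be the fraction of its members that meet $N[Y]$, and let $\sigma$ be the sum of $\varphi(a,b)$ over all split pairs. By Lemma~\ref{lem:potential}(a), we can compute $\sigma$ in polynomial time.

\smallskip
\emph{Case 1: $\sigma\ge M/2$.}
For $y\in Y$, let $\varphi_y(a,b)$ be the fraction of the members of $\Pi_X(a,b)$ that meet $N[y]$. We have $\sum_{y\in Y}\varphi_y(a,b)\ge\varphi(a,b)$. So for some $y\in Y$, the sum of $\varphi_y(a,b)$ over the split pairs is at least $M/(2d)$. A prefix that meets $N[y]$ does not belong to $\Pi_{X\sm N[y]}(a,b)$. Parts (b) and (c) of Lemma~\ref{lem:potential} now give
\[
\Psi(X)-\Psi(X\sm N[y])\ \ge\ \frac{M}{4d}\ \ge\ \frac{n^2}{32d}\;,
\]
which is outcome (A).

\smallskip
\emph{Case 2: $\sigma<M/2$.}
Let $\cA$ be the family of all $y$-legs with $y\in Y$. By the pigeonhole principle, $\cA$ has at most $d(r-1)$ pairwise anticomplete members. Lemma~\ref{lem:packing}, with $p=d(r-1)$ and $s=t$, gives an explicit branching tree for $X$ of the required cost whose leaves contain no member of $\cA$.

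Let $X'$ be a leaf and let $(a,b)$ be a split pair. We claim that every member of $\Pi_{X'}(a,b)$ meets $N[Y]$. Suppose that $P$ is an induced path from $a$ to $b$ in $G[X']$ whose prefix avoids $N[Y]$. As $X'\subseteq X$, the path lies in $C$, and as $(a,b)$ is split, it meets $N[Y]$. Let $x$ be its first vertex in $N[Y]$. At least $t$ vertices precede $x$ on $P$, and all of them lie outside $N[Y]$. In particular $x\notin Y$, since otherwise its predecessor would be in $N[Y]$. So $x$ has a neighbour $y\in Y$. Then $x$ and the $t-1$ vertices immediately before it form a $y$-leg contained in $X'$. This contradiction proves the claim.

Consequently, at least a fraction $1-\varphi(a,b)$ of the members of $\Pi_X(a,b)$ are absent from $\Pi_{X'}(a,b)$. By Lemma~\ref{lem:potential},
\[
\Psi(X)-\Psi(X')\ \ge\ \frac{M-\sigma}{2}\ \ge\ \frac M4\ \ge\ \frac{n^2}{32}\;,
\]
which is outcome (B).
\end{proof}

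\begin{lemma}\label{lem:halve}
There is an explicit branching tree for $V(G)$, of cost $O(\log^2 n)$, such that for every leaf $X$, all components of $G[X]$ have at most $n/2$ vertices.
\end{lemma}

\begin{proof}
Start with the single node $V(G)$. As long as there is a leaf $X$ such that $G[X]$ has a component with more than $n/2$ vertices, apply Lemma~\ref{lem:step} to $X$. In outcome (A), branch on $y$. In outcome (B), replace $X$ by the tree given by the lemma. The new leaves are proper subsets of $X$; in outcome (B) this is because their potential is smaller. So the process ends. The resulting tree is explicit, since the construction can be replayed along any given path from the root.

Consider a path from the root to a leaf. Along it, $\Psi$ is non-negative, never increases, and starts from at most $tn^2\ln n$. The path therefore contains at most $32dt\ln n$ inclusions arising from outcome (A). It also passes through at most $32t\ln n$ trees arising from outcome (B), each of which contributes at most $1+drt^2\ln(n+1)$ inclusions. The total is $O(\log^2 n)$.
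\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spider}]
Graphs with at most one vertex are handled directly. For a larger graph, traverse the tree of Lemma~\ref{lem:halve} depth first, and evaluate it using~\eqref{eq:branch}. At a leaf $X$, use~\eqref{eq:prod}, and compute $Z(C)$ for each component $C$ of $G[X]$ by a recursive call on $G[C]$. This graph is again $d$-separable and $S_{r,t}$-free, and has at most half as many vertices.

Each call visits $n^{O(\log^2 n)}$ nodes and makes $n^{O(\log^2 n)}$ recursive calls. The depth of the recursion is at most $1+\log_2 n$. So there are $n^{O(\log^3 n)}$ steps in total, and only polynomially many values are stored at any time.

Every number computed has the form $Z(X)$ or $w(v)Z(X\sm N[v])$. It is thus a sum of at most $2^n$ products of weights of distinct vertices. The product of the denominators of the weights is a common denominator, so these numbers have polynomial bit length.
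\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $k,t\ge2$ such that some member of $\cF$ is an induced subgraph of $kS_t$, and some member of $\cF$ is an induced subgraph of $kL_t$. Let $G$ be $\cF$-free, and let $\cA$ be the family of vertex sets that induce $S_t$ or $L_t$ in $G$. These sets have at most $3t+1$ vertices. At most $2(k-1)$ of them are pairwise anticomplete, as otherwise $G$ would contain $kS_t$ or $kL_t$ as an induced subgraph.

By Lemma~\ref{lem:packing}, $V(G)$ has an explicit branching tree of cost $O(\log n)$ in which every leaf $X$ induces a $\{S_t,L_t\}$-free graph. By Lemma~\ref{lem:separator}, each such graph $G[X]$ is $(3t+2)$-separable, so Theorem~\ref{thm:spider} computes $Z(X)$. There are $n^{O(\log n)}$ leaves, and~\eqref{eq:branch} combines their values into $\nbWIS(G,w)$.
\end{proof}

The choices made by the algorithm do not depend on the weights, and it only adds and multiplies. Running it with weights $\lambda w(v)$, where $\lambda$ is an indeterminate, therefore gives the total weight of the independent sets of every size within the same bounds.

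\section{The hard classes}\label{sec:hard}

We reduce from two problems on graphs of maximum degree three: counting independent sets, which is \numP-hard by~\cite{Gre00}, and counting matchings, which is \numP-hard by~\cite{XZZ07}. The choice of subdivided graphs goes back to Alekseev~\cite{Ale82}, and the interpolation method to Valiant~\cite{Val79} and Vadhan~\cite{Vad01}. Hardness is with respect to polynomial time Turing reductions.

Let $G$ be a graph of maximum degree at most three with $m$ edges. Let $G^{(k)}$ be obtained by replacing each edge of $G$ by a path with $k$ inner vertices, and let $L(G^{(k)})$ be its line graph. For $k\ge 1$, both graphs have maximum degree at most three.

\begin{lemma}\label{lem:subdivide}
Let $k\ge h\ge 1$. Every induced subgraph of $G^{(k)}$ with at most $h$ vertices belongs to $\cS$. Every induced subgraph of $L(G^{(k)})$ with at most $h$ vertices belongs to $\cL$.
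\end{lemma}

\begin{proof}
In $G^{(k)}$, every cycle, and every path between two vertices of degree three, has more than $h$ vertices and more than $h$ edges. So a subgraph with at most $h$ vertices, or with at most $h$ edges, is a forest with at most one vertex of degree three in each component. Such a forest is a tripod. Finally, an induced subgraph of $L(G^{(k)})$ with at most $h$ vertices is the line graph of a subgraph of $G^{(k)}$ with at most $h$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $h\ge3$ such that all members of $\cF$ have at most $h$ vertices, and let $K$ consist of the $m+1$ smallest odd integers that are at least $h$. Let $p_j$ be the number of independent sets of a path on $j$ vertices. Then $p_0=1$, $p_1=2$ and $p_j=p_{j-1}+p_{j-2}$. Consecutive terms are coprime and the sequence is increasing, so no two of the vectors $(p_j,p_{j-1})$ are proportional. A homogeneous polynomial of degree $m$ in two variables can therefore be recovered from its values at $m+1$ of these vectors, by univariate interpolation.

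\smallskip
\emph{Case 1: $\cF$ contains no graph in $\cS$.}
By Lemma~\ref{lem:subdivide}, $G^{(k)}$ is $\cF$-free for all $k\in K$. For $U\subseteq V(G)$, let $e_i(U)$ be the number of edges of $G$ with exactly $i$ ends in $U$, and define
\[
\Phi(\alpha,\beta)=\sum_{U\subseteq V(G)}(\alpha+\beta)^{e_0(U)}\,\alpha^{e_1(U)}\,\beta^{e_2(U)}\;.
\]
This polynomial is homogeneous of degree $m$. Suppose that an independent set of $G^{(k)}$ meets $V(G)$ in $U$. On the path replacing an edge with $i$ ends in $U$, there are $p_{k-i}$ ways to choose its inner vertices. Hence
\[
\nbIS(G^{(k)})=\Phi(p_{k-1},p_{k-2})\;.
\]
These values, for $k\in K$, determine $\Phi$. The number $\Phi(1,0)$ counts the sets $U$ with $e_2(U)=0$, and so equals $\nbIS(G)$.

\smallskip
\emph{Case 2: $\cF$ contains no graph in $\cL$.}
By Lemma~\ref{lem:subdivide}, $L(G^{(k)})$ is $\cF$-free for all $k\in K$. Its independent sets are the matchings of $G^{(k)}$. A \emph{selection} is a set $D$ of pairs $(v,e)$, where $v$ is an end of the edge $e$ of $G$, in which every vertex $v$ occurs at most once. Let $e_i(D)$ be the number of edges of $G$ that occur exactly $i$ times in $D$, and define
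\[
\Phi'(\alpha,\beta)=\sum_{D}(\alpha+\beta)^{e_0(D)}\,\alpha^{e_1(D)}\,\beta^{e_2(D)}\;,
\]
where the sum is over all selections. The edges of a matching of $G^{(k)}$ that are incident with $V(G)$ correspond to a selection $D$. The path replacing an edge $e$ has $k-1$ further edges. If $e$ occurs $i$ times in $D$, the matching can be completed on these edges in $p_{k-1-i}$ ways. Hence
\[
\nbIS\bigl(L(G^{(k)})\bigr)=\Phi'(p_{k-2},p_{k-3})\;.
\]
As before, these values determine $\Phi'$. The number $\Phi'(0,1)$ counts the selections with $e_1(D)=0$, and these correspond bijectively to the matchings of $G$.

\smallskip
In both cases we have solved a \numP-hard problem in polynomial time, using $m+1$ queries on $\cF$-free graphs of maximum degree at most three.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bip}]
Bipartite graphs exclude the triangle $L_1\in\cL$. So if $\cF$ contains a tripod, Theorem~\ref{thm:main}(i) applies to $\cF\cup\{L_1\}$. Otherwise, the reduction of Case~1 above applies, and the graphs $G^{(k)}$ that it uses are bipartite because $k$ is odd.
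\end{proof}

\section{Conclusion}

For a class defined by finitely many forbidden induced subgraphs, exact counting of independent sets is either quasi-polynomial or \numP-hard, and the forbidden graphs tell us directly which. The main question left is whether polynomial time suffices throughout case~(i) of Theorem~\ref{thm:main}. A more modest goal is to match the bound $n^{O(\log^2 n)}$ known for $P_t$-free graphs. The extra logarithm in our exponent comes entirely from outcome (B) of Lemma~\ref{lem:step}.

A second direction concerns classes with infinitely many forbidden induced subgraphs. Theorem~\ref{thm:spider} covers some of them, but it says nothing about classes that contain all spiders. These include the strongly orderable and weakly chordal graphs considered in~\cite{HM21}. It would be interesting to find a structural criterion for tractability that covers both kinds of classes.

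\end{document}
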